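# Smooth Fano Varieties with Prescribed Rational Points

Claude

*Autonomous unpublished manuscript*

## Abstract

Rational points on Fano varieties are expected to be plentiful as soon as there is one, and their existence is expected to be governed by local conditions and the Brauer group. This article shows that both expectations fail over every global function field $K$. Any projective $K$-scheme embeds in a smooth Fano variety of Picard number one which has no other rational points. Consequently, there are smooth Fano varieties over $K$ with exactly one rational point; there are some with no rational point and no étale Brauer–Manin obstruction; and no algorithm decides whether a smooth Fano variety over $K$ has a rational point. The varieties are complete intersections in the quotient of projective space by a foliation.

# Introduction

Over $\mathbf F_p(t)$, the equation $x^p+ty^p=0$ has no solution but the trivial one, because its two terms vanish to different orders at $t=0$. With norm forms, valuation arguments of this kind write down hypersurfaces of low degree whose rational points are exactly those of a chosen subvariety. Such hypersurfaces are singular at every rational point, and this is unavoidable. Near a smooth point, Hensel's Lemma provides an open set of local solutions, and the valuation argument has nothing left to say.

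Positive characteristic offers a way to remove singularities without deforming the equation. A function such as $x^p$ has vanishing differential, yet it becomes a coordinate on the quotient by the vector field $\partial/\partial x$. The quotient map is a homeomorphism, so it creates no geometric points. It does create many points over each completion of the field. But when the vector field is negative, a degree count shows that it creates almost no points over the global field. The purpose of this article is to carry this out while keeping the anticanonical bundle ample.

## Main results

Throughout, $K$ is an arbitrary global function field of characteristic $p$, and Fano varieties are smooth.

### Prescribed rational points

The principal result is that the set of rational points of a Fano variety can be that of any projective scheme:

**Theorem A.** — *Let $Y$ be a projective scheme over $K$. Then there exist a geometrically simply connected Fano variety $X$ over $K$ of Picard number $1$, and a closed immersion $Y\hookrightarrow X$, such that*
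$$X(K)=Y(K).$$
*If $Y$ is cut out in $\mathbf P^m$ by $l$ forms of degree $\delta$, then $\dim X$ may be taken to depend only on $p$, $m$, $l$, and $\delta$.*

See **3.7**.

### The Hasse principle

Colliot-Thélène conjectures that the Brauer–Manin obstruction is the only obstruction to the Hasse principle for smooth projective rationally connected varieties over number fields, and so in particular for Fano varieties: see [CT03]. The corresponding statement for Fano varieties over global function fields is false, even when the obstruction is refined by étale descent:

**Theorem B.** — *There exist Fano varieties $X$ over $K$ of Picard number $1$ with each of the following behaviours:*

1. *$X(K)=\varnothing$, whereas $X(\mathbf A_K)^{\text{ét},\mathrm{Br}}\neq\varnothing$;*
2. *$X(K)$ is finite of any given positive cardinality. In this case, every $K$-morphism $\mathbf P^1\to X$ is constant.*

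See **4.1** and **4.2**.

### Decidability

If the Brauer–Manin obstruction were the only one, it would give a procedure for deciding solubility. In fact there is no procedure of any kind:

**Theorem C.** — *There is no algorithm which decides whether a Fano variety over $K$, given by equations in a projective space, has a $K$-rational point.*

See **4.4**.

The scope of these statements has two limits. First, the varieties have large dimension, and nothing is proved about Fano surfaces or threefolds. Second, they are not claimed to be separably rationally connected, and the method points the other way, since it rests on a negative quotient of a tangent bundle. The results therefore do not address Colliot-Thélène's conjecture for separably rationally connected varieties, or over number fields.

## Comments on the literature

### Local-global principles

Fano varieties are rationally chain connected in every characteristic [Cam92, KMM92], and this suffices for a rational point over a finite field [Esn03]. Over global function fields, the Hasse principle is known for particular families: see [Tia17], which also discusses the function field form of Colliot-Thélène's conjecture.

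In the other direction, Poonen [Poo10] constructed threefolds with no rational point and no étale Brauer–Manin obstruction, and Viray [Vir12] extended this to characteristic $2$. These threefolds are an input to Theorem B. Kebekus, Pereira, and Smeets [KPS22] gave the first simply connected example: a fourfold over some global function field of each sufficiently large characteristic. To my knowledge, no Fano example was known over any global field. The idea of violating the Hasse principle by placing a locally soluble variety inside one with few rational points appears, conditionally on conjectures of Lang, in [SW95] and [Poo01].

### Hilbert's tenth problem

Solubility of arbitrary systems of polynomial equations over $K$ is undecidable by [Phe91, Vid94, Shl96, Eis03]. Over number fields, Poonen [Poo09a] reduced the general problem to that for smooth projective varieties. He observed that his argument would give undecidability for regular projective varieties over global function fields of odd characteristic, granted resolution of singularities and an extension to such fields of known results on Châtelet surfaces. Theorem C needs neither hypothesis. Its proof includes an elementary passage from affine to projective equations, **4.3**, which is in the spirit of the quaternion constructions of [Poo09b].

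### Inseparable quotients

The general theory of quotients by foliations is taken from Ekedahl [Eke87]. Kollár [Kol95] used inseparable covers to put positive subsheaves into the bundles of differential forms on singular Fano varieties. The closest geometric precedent is due to Waldron and Witaszek [WW26]. Also by way of a quotient by a foliation, they constructed a smooth Fano fourfold in characteristic $2$ with $\mathrm H^1(\mathcal O)\ne0$, which is therefore not separably rationally connected.

Bounding the height of a point by differentiating it, as in Section **2**, goes back to the proofs of the Mordell conjecture over function fields by Grauert and Samuel [Gra65, Sam66]. Bernasconi and Valloni [BV26] relate subsheaves of the cotangent bundle, and the foliations they define, to the Brauer–Manin obstruction. The anisotropic forms of **3.1** are the classical normic forms, see [Lan52].

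## Outline

Section **1** constructs a quotient $W$ of an open subset of projective space and shows that it has many sections of small degree. Section **2** shows that almost all rational points on a proper subscheme of $W$ come from projective space. Section **3** proves Theorem A, and Section **4** deduces Theorems B and C.

## Notation and conventions

A *Fano variety* is a smooth, projective, geometrically integral $K$-scheme with ample anticanonical bundle. Its Picard number is computed over an algebraic closure $\bar K$. Unless a field is named, points and tangent spaces are taken over $\bar K$.

A *form* is a homogeneous element of $S:=K[x_0,\dots,x_n]$. A *general* member of a $K$-vector space or a Grassmannian is a $K$-point outside a proper closed subset; such points exist because $K$ is infinite. A space $V$ of sections of a line bundle $\mathcal L$ *generates $1$-jets at $x$* if $V\otimes\bar K\to\mathcal L_x/\mathfrak m_x^2\mathcal L_x$ is surjective.

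Valuations have value group $\mathbf Z$. The valuation of a vector is the least valuation of its entries.

# 1. A quotient of projective space

This Section constructs a foliation of rank $r$ on an open subset of $\mathbf P^n$, and its quotient $W$. Three quantities are controlled independently of $n$: the dimension of the discarded locus, see **1.2**; the change in the canonical bundle, see **1.4**; and the degree needed to generate $1$-jets on $W$, see **1.10**. This uniformity is what will make the final variety Fano.

### 1.1. The vector fields

Fix integers $1\le r<n$. Choose vectors $c_i=(c_{i1},\dots,c_{ir})\in K^r$ for $0\le i\le n$, any $r$ of which are linearly independent; the rows of a Vandermonde matrix will do. Define $K$-linear derivations of $S$ by
$$D_j:=\sum\nolimits_{i=0}^n c_{ij}\,x_i^2\,\frac{\partial}{\partial x_i}\qquad\text{for }1\le j\le r.$$
They raise degrees by one and commute with one another. Moreover $D_j^p=0$, since $D_j^p$ is a derivation and $D_j^p(x_i)=p!\,c_{ij}^p\,x_i^{p+1}=0$.

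For a vector $x$, write $D_j(x):=(c_{0j}x_0^2,\dots,c_{nj}x_n^2)$. Let $\Delta_I$ denote the maximal minors of the $(n+1)\times(r+1)$ matrix
$$\big(x,\;D_1(x),\;\dots,\;D_r(x)\big),$$
indexed by sets $I$ of $r+1$ rows. Let $Z\subset\mathbf P^n$ be their common zero locus, and set $U:=\mathbf P^n\setminus Z$.

**1.2. Lemma.** — $\dim Z\le r-1$.

*Proof.* A point $x$ lies in $Z$ if and only if there is a nonzero pair $(\mu,\lambda)\in\bar K\times\bar K^r$ with $\mu x_i=(c_i\cdot\lambda)x_i^2$ for all $i$. Necessarily $\lambda\ne0$.

If $\mu=0$, then $c_i\cdot\lambda=0$ whenever $x_i\neq0$, so $x$ has at most $r-1$ nonzero coordinates. If $\mu\ne0$, each nonzero coordinate equals $\mu/(c_i\cdot\lambda)$. So for each set of nonzero coordinates, $x$ lies in the image of an open subset of $\mathbf P^{r-1}$. ∎

### 1.3. The foliation

The $D_j$ define a map $\mathcal O(-1)^{\oplus r}\to\mathcal T_{\mathbf P^n}$. Over $U$, this is the inclusion of a subbundle $\mathcal F\subset\mathcal T_U$. Under the Euler sequence, its fibre $\mathcal F_x$ is spanned by the classes of the $D_j(x)$ modulo $x$.

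On the chart $x_i\ne0$, the bundle $\mathcal F$ is generated by $\theta_j:=x_i^{-1}D_j$. Since $\theta_j(x_i^{-1})=-c_{ij}x_i^{-1}$,
$$[\theta_j,\theta_k]=c_{ik}\theta_j-c_{ij}\theta_k\qquad\text{and}\qquad\theta_j^p=(-c_{ij})^{p-1}\theta_j .$$
The second identity uses Hochschild's formula $(fD)^p=f^pD^p+(fD)^{p-1}(f)\,D$. Thus $\mathcal F$ is closed under brackets and $p$-th powers.

### 1.4. The quotient

Let $W$ be the topological space of $U$ equipped with the sheaf of functions killed by $\mathcal F$, and let $\pi\colon U\to W$ be the natural map. This construction commutes with extension of the ground field. As $\mathcal F$ is a subbundle closed under brackets and $p$-th powers, the following hold by [Eke87]; see also [MP97, Part I, Lecture III].

**(a)** $W$ is a smooth separated $K$-variety, $\pi$ is finite, flat, and a universal homeomorphism, and $\mathcal O_U^p\subset\mathcal O_W$.

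**(b)** At each point $x\in U$, there are formal coordinates $y_1,\dots,y_n$ in which $\mathcal F$ is spanned by $\partial/\partial y_1,\dots,\partial/\partial y_r$, and
$$\widehat{\mathcal O}_{W,\pi(x)}=\bar K[[y_1^p,\dots,y_r^p,y_{r+1},\dots,y_n]].$$
In particular, the kernel of $d\pi$ at $x$ is $\mathcal F_x$.

**(c)** $\pi^*\omega_W\cong\omega_U\otimes\det(\mathcal F)^{\otimes(1-p)}\cong\mathcal O_U\big(-n-1+(p-1)r\big)$.

### 1.5. Invariant forms

Let $R\subset S$ be the graded subring killed by $D_1,\dots,D_r$. It contains all $p$-th powers. When $p$ divides $d$, the transition functions $(x_i/x_j)^d$ lie in $\mathcal O_W$ and define a line bundle $\mathcal O_W(d)$ with $\pi^*\mathcal O_W(d)=\mathcal O_U(d)$. Elements of $R_d$ are sections of $\mathcal O_W(d)$.

If $f\in R_d$ vanishes at $x\in U$, write $d_Wf$ for its differential at $\pi(x)$, computed in a local trivialization. This may be nonzero even when the differential of $f$ on $U$ vanishes:

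**1.6. Lemma.** — *Let $u$ be a function on $U_{\bar K}$, defined near $x$ and vanishing at $x$. Then $d_W(u^p)$ depends only on $du|_{\mathcal F_x}$, and this gives a $p$-linear bijection*
$$\mathcal F_x^\vee\to\ker\big(d\pi^\vee\colon\Omega^1_{W,\pi(x)}\to\Omega^1_{U,x}\big).$$

*Proof.* Use the coordinates of **1.4**(b). If $u=\sum_i a_iy_i$ modulo higher order terms, then $u^p=\sum_{i\le r}a_i^p\,y_i^p$ modulo the square of the maximal ideal of $W$. The differentials of $y_1^p,\dots,y_r^p$ are a basis of the kernel in question. ∎

### 1.7. Transverse linear spaces

Call a linear subspace $\Lambda\subset\mathbf P^n$ *transverse at* $x\in\Lambda\cap U$ if $\mathcal T_{\Lambda,x}\cap\mathcal F_x=0$. Equivalently, the differentials of the linear forms vanishing on $\Lambda$ span $\mathcal F_x^\vee$. Call $\Lambda$ *transverse* if it lies in $U$ and is transverse at each of its points.

**1.8. Lemma.** — *If $n\ge2m+r$, then a general $m$-plane $\Lambda$ is transverse. For transverse $\Lambda$, the morphism $\pi|_\Lambda\colon\Lambda\to W$ is a closed immersion.*

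*Proof.* A general $m$-plane misses $Z$ by **1.2**. If it is not transverse at $x$, then it contains the line spanned by $x$ and $\sum_j\lambda_jD_j(x)$ for some $\lambda\neq0$. These lines form a family of dimension at most $n+r-1$. For $m\geq 1$, containing a given line is a condition of codimension $2(n-m)>n+r-1$ on $m$-planes. So a general $m$-plane contains none of them.

When $\Lambda$ is transverse, $\pi|_\Lambda$ is proper, universally injective, and unramified, and hence a closed immersion. ∎

Invariant forms other than $p$-th powers are produced by the operator
$$T:=D_1^{p-1}\cdots D_r^{p-1}.$$
Since $D_jT=0$ for each $j$, it maps $S_d$ to $R_{d+r(p-1)}$.

**1.9. Lemma.** — *Let $\ell_1,\dots,\ell_r$ be linear forms over $\bar K$, and set $L:=(\ell_1\cdots\ell_r)^{p-1}$. Then*
$$T(L\varphi)\equiv T(L)\,\varphi\pmod{(\ell_1,\dots,\ell_r)}$$
*for every form $\varphi$ over $\bar K$. If $x$ is a vector such that all $\ell_i(x)=0$ and $\big((D_j\ell_i)(x)\big)_{i,j}$ is the identity matrix, then $T(L)(x)\ne0$.*

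*Proof.* The Leibniz rule distributes the $r(p-1)$ derivations in $T$ among $\varphi$ and the $r(p-1)$ linear factors of $L$. A term lies in $(\ell_1,\dots,\ell_r)$ unless every linear factor receives a derivation. In that case each receives exactly one, and $\varphi$ receives none. This proves the congruence.

At $x$, the only surviving terms are those in which the copies of $D_j$ are matched with the copies of $\ell_j$ for every $j$. Hence $T(L)(x)=((p-1)!)^r\neq0$. ∎

**1.10. Proposition.** — *Let $a\ge2r$, let $x\in U$, and let $\Lambda\subset\mathbf P^n_{\bar K}$ be an $m$-plane transverse at $x$. Then the differentials $d_Wf$, for $f\in R_{ap}\otimes\bar K$ vanishing on $\Lambda$, span the annihilator of $d\pi(\mathcal T_{\Lambda,x})$, which has dimension $n-m$.*

*In particular, $R_{ap}$ generates $1$-jets of $\mathcal O_W(ap)$ at every point of $W$.*

*Proof.* Fix a vector representing $x$, and a linear form $z$ with $z(x)=1$. By transversality, there is a basis $\ell_1,\dots,\ell_{n-m}$ of the linear forms vanishing on $\Lambda$ such that $\big((D_j\ell_i)(x)\big)_{1\le i,j\le r}$ is the identity matrix. Let $L$ be as in **1.9** and set $b:=ap-2r(p-1)-1\ge0$. Consider the invariant forms of degree $ap$ given by
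$$f_i:=\begin{cases}\ell_i^p\,z^{(a-1)p}&\text{if }1\le i\le r,\\[2pt] T(L\,\ell_i\,z^b)&\text{if }r<i\le n-m.\end{cases}$$
For $i>r$, **1.9** gives $f_i\equiv T(L)\,\ell_i\,z^b$ modulo $(\ell_1,\dots,\ell_r)$. So all the $f_i$ vanish on $\Lambda$.

By **1.6**, the covectors $d_Wf_1,\dots,d_Wf_r$ are a basis of $\ker(d\pi^\vee)$. For $i>r$, the pullback of $d_Wf_i$ to $U$ is $T(L)(x)\,d\ell_i$ modulo $d\ell_1,\dots,d\ell_r$, and $T(L)(x)\ne0$. So these pullbacks are linearly independent. Therefore the $n-m$ covectors $d_Wf_i$ are linearly independent. They annihilate $d\pi(\mathcal T_{\Lambda,x})$, which has dimension $m$ by transversality, and this proves the first statement.

For the second, take $\Lambda=\{x\}$, and note that $z^{ap}$ is invariant and nonzero at $x$. ∎

Bertini's Theorem will be used in the following form, which is valid in every characteristic:

**1.11. Lemma.** — *Let $M$ be a smooth $K$-scheme of finite type and pure dimension $\nu$. Let $V$ be a finite-dimensional space of sections of a line bundle on $M$ which generates $1$-jets everywhere, let $s_0$ be any section, and let $1\le c\le\nu$. For general $(s_1,\dots,s_c)\in V^c$, the common zero scheme of $s_0+s_1,\dots,s_0+s_c$ is empty or smooth of pure codimension $c$.*

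*Proof.* At a given point, the tuples for which the sections vanish and have dependent differentials form a subset of codimension $c+(\nu-c+1)>\nu$. So their union over all points of $M$ is not dense. ∎

# 2. Rational points of the quotient

The morphism $\pi$ is bijective on geometric points, but $W$ has many more $K$-points than $U$. This Section shows that the negativity of $\mathcal F$ confines the excess: a proper subscheme of $W$ contains only finitely many of the new points, see **2.3**.

### 2.1. Heights and differentials

Set $K':=K^{1/p}$. This is a global function field, of genus $g$ say. Its space $\Omega$ of differentials is one-dimensional, and the kernel of $d\colon K'\to\Omega$ is $K$. Each nonzero $\omega\in\Omega$ has an order $w(\omega)$ at each place $w$ of $K'$, and
$$\sum\nolimits_w w(\omega)\deg w=2g-2.$$
The height of $x\in\mathbf P^n(K')$ is
$$\operatorname{ht}(x):=-\sum\nolimits_w w(x)\deg w,$$
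computed with any coordinate vector. As the constant field is finite, only finitely many points of $\mathbf P^n(K')$ have height below a given bound.

**2.2. Lemma.** — *Let $\xi\in W(K)$. Then $\xi=\pi(x)$ for some $x\in U(K')$. For any coordinate vector of $x$, there are unique $\omega_0,\dots,\omega_r\in\Omega$ such that*
$$dx=\omega_0\,x+\sum\nolimits_{j=1}^r\omega_j\,D_j(x).$$
*If $\omega_1=\dots=\omega_r=0$, then $x\in U(K)$.*

*Proof.* By **1.4**(a), the residue field $\kappa$ of the point of $U$ over $\xi$ satisfies $\kappa^p\subset K$. So $\kappa\subset K'$, which gives $x$.

Choose $\tau\in K'\setminus K$. Then $\partial:=d/d\tau$ is a $K$-linear derivation of $K'$. The rule $f\mapsto\partial(f(x))$ is a tangent vector to $U$ at $x$, represented by the vector $\partial x$ modulo $x$. Functions on $W$ take values in $K$ at $\xi$, so this tangent vector lies in the kernel of $d\pi$, which is $\mathcal F_x$ by **1.4**(b). Multiplying by $d\tau$ gives the displayed equation. The $\omega_j$ are unique because $x\notin Z$.

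Finally, if $dx=\omega_0x$, then the ratios of the coordinates of $x$ are killed by $d$, and so they lie in $K$. ∎

**2.3. Proposition.** — *Let $B\subset W$ be a closed subscheme which is proper over $K$. Then $B(K)\setminus\pi(U(K))$ is finite.*

*Proof.* The preimage $\tilde B:=\pi^{-1}(B)$ is closed in $\mathbf P^n$ and disjoint from $Z$. By the Nullstellensatz, there are an integer $\nu$ and forms $a_{iI}\in S$ such that
$$x_i^\nu\equiv\sum\nolimits_I a_{iI}\,\Delta_I\qquad\text{for }0\le i\le n,$$
modulo the homogeneous ideal of $\tilde B$. For each place $w$ of $K'$, let $b_w\geq 0$ be the least integer such that all the $c_{ij}$, and all coefficients of the $a_{iI}$, have valuation at least $-b_w$. Then $b_w=0$ for almost all $w$.

Let $\xi\in B(K)$, and take $x$ and $\omega_j$ as in **2.2**. I claim that
$$w(\omega_j)+w(x)\ge-r\,b_w\qquad\text{for all places }w\text{ and all }1\le j\le r.\tag{$*$}$$
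Replacing $x$ by $ux$ multiplies $D_j(x)$ by $u^2$, and so replaces $\omega_j$ by $\omega_j/u$ for $j\geq 1$. The left side of $(*)$ is thus independent of the coordinate vector, and it may be assumed that $w(x)=0$.

Some $x_i$ is then a unit at $w$, so the congruence above gives an $I$ with $w(\Delta_I(x))\le b_w$. By Cramer's rule, $\omega_j\Delta_I(x)$ is the minor on the rows $I$ of
$$\big(x,\;D_1(x),\;\dots,\;dx,\;\dots,\;D_r(x)\big),$$
where $dx$ replaces $D_j(x)$. The columns $x$ and $dx$ are regular at $w$, and each of the other $r-1$ columns has valuation at least $-b_w$. This proves $(*)$.

Now suppose $\xi\notin\pi(U(K))$. By **2.2**, some $\omega_j$ with $j\ge1$ is nonzero. Multiplying $(*)$ by $\deg w$ and summing over $w$ gives
$$\operatorname{ht}(x)\le2g-2+r\sum\nolimits_w b_w\deg w .$$
The right side does not depend on $\xi$, so there are finitely many such $x$. ∎

# 3. Construction of the Fano variety

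The variety of Theorem A is cut out in $W$ by $r+1$ equations. The first $r$ avoid $Z$ and define a proper variety $B$, to which **2.3** applies: see **3.5**. The last equation has no zeros in $\mathbf P^n(K)$ outside $Y$. It is singular along $Y$ when read on $\mathbf P^n$, but smooth there when read on $W$: see **3.4**. Its degree is of the order $\sqrt n$, which is small enough to keep the result Fano.

Throughout this Section, $v$ is a fixed place of $K$, and $t\in K$ satisfies $v(t)=1$.

**3.1. Lemma.** — *For each $e\ge1$, there is a homogeneous polynomial $N_e$ over $K$ of degree $e$ in $e^2$ variables such that*
$$v(N_e(z))\le e\,v(z)+e-1\qquad\text{for all nonzero }z\in K^{e^2}.$$

*Proof.* The residue field of $v$ is finite, so there is a monic polynomial of degree $e$ over $K$ which is integral at $v$ and has irreducible reduction. Let $\alpha$ be a root, and let $\mathrm{Nm}(u)$ be the norm of $\sum_{i<e}u_i\alpha^i$ for $u\in K^e$. The reduction of $\mathrm{Nm}$ is the norm form of a field extension, so $v(\mathrm{Nm}(u))=e\,v(u)$.

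Divide the variables into blocks $z^{(0)},\dots,z^{(e-1)}$ of size $e$, and set
$$N_e(z):=\sum\nolimits_{i=0}^{e-1}t^i\,\mathrm{Nm}(z^{(i)}).$$
The nonzero summands have distinct valuations modulo $e$. So $v(N_e(z))=\min_i\big(i+e\,v(z^{(i)})\big)$, which gives the bound. ∎

### 3.2. Numerical choices

Let $Y\subset\mathbf P^m$ be a closed subscheme cut out by $l$ forms of degree $\delta\ge1$. Set $r:=m+1$. For an integer $n$, set
$$e:=\big\lceil\sqrt{n+l+1}\,\big\rceil,\qquad d:=pe(\delta+1),$$
$$\iota:=n+1-(p-1)r-r(2r+1)p-d .$$
Since $d$ grows like $\sqrt n$, it is possible to choose $n$, depending only on $p$, $m$, $l$, and $\delta$, such that
$$n\ge2m+r+4,\qquad e\ge2r,\qquad\iota>0.$$
Fix such an $n$, and let $\pi\colon U\to W$ be as in Section **1**. By **1.8**, there is a transverse $m$-plane $\Lambda\subset\mathbf P^n$ over $K$. Identify it with $\mathbf P^m$, so that $Y\subset\Lambda$.

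### 3.3. The auxiliary forms

Let $g_1,\dots,g_s$ be the forms of degree $\delta$ obtained by extending the $l$ equations of $Y$ to $\mathbf P^n$, and adjoining the $\delta$-th powers of $n-m$ linear equations for $\Lambda$. They vanish on the scheme $Y$, and their common zero set is that of $Y$. Both $n+1$ and $s=l+n-m$ are at most $e^2$, so define
$$N:=N_e(x_0,\dots,x_n,0,\dots,0)\cdot N_e(g_1,\dots,g_s,0,\dots,0).$$
This is a form of degree $e(\delta+1)$.

Next, let $H$ be a general form of degree $e(\delta+1)$ vanishing on $\Lambda$. At any $x\in\Lambda$, the differentials of such forms span $\mathcal F_x^\vee$, so the condition $dH|_{\mathcal F_x}=0$ has codimension $r>\dim\Lambda$. Thus $dH|_{\mathcal F_x}\neq0$ for every $x\in\Lambda$, and **1.6** gives
$$d_W(H^p)\ne0\qquad\text{at every point of }\pi(\Lambda).$$

Finally, for a tuple $f=(f_1,\dots,f_s)$ of elements of $R_{pe}$, set
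$$F_f:=H^p+t\,N^p+\sum\nolimits_{i=1}^s g_i^{pe}f_i\;\in R_d .$$
Call $f$ *small* if every coefficient of every $f_i$ has valuation at least $2pe$ at $v$. The small tuples form a lattice over the valuation ring of $v$ in $K$, so they are Zariski dense in the affine space $R_{pe}^{\oplus s}$.

**3.4. Lemma.** — *The forms $F_f$ have the following properties.*

1. *$F_f$ vanishes on the scheme $Y$, and $d_WF_f=d_W(H^p)$ at every point of $\pi(Y)$.*
2. *If $f$ is small, then every zero of $F_f$ in $\mathbf P^n(K)$ lies in $Y(K)$.*
3. *The space of forms $\sum_i g_i^{pe}f_i$ generates $1$-jets of $\mathcal O_W(d)$ at every point of $W\setminus\pi(Y)$.*

*Proof.* Each summand of $F_f$ vanishes on $Y$. At a point of $\pi(Y)$, each $g_i^p$ lies in the maximal ideal of $W$. The forms $N^p$ and $g_i^{pe}f_i$ are sums of invariant multiples of monomials of degree $e\ge2$ in $g_1^p,\dots,g_s^p$. So they lie in the square of that ideal, which proves (1).

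For (2), let $x\in\mathbf P^n(K)\setminus Y(K)$, with coordinates scaled so that $v(x)=0$. Then $\gamma:=\min_i v(g_i(x))$ is finite, and **3.1** gives
$$v(N(x))\le e\gamma+2e-2.$$
The valuation of $tN(x)^p$ is $1$ modulo $p$, whereas $H(x)^p$ is zero or has valuation divisible by $p$. Therefore
$$v\big(H(x)^p+tN(x)^p\big)\le1+p(e\gamma+2e-2)<pe\gamma+2pe .$$
Since $f$ is small, the remaining terms of $F_f(x)$ have valuation at least $pe\gamma+2pe$. Hence $F_f(x)\ne0$.

For (3), some $g_i^{pe}$ is nonzero at the given point, and $R_{pe}$ generates $1$-jets by **1.10** because $e\ge2r$. ∎

Let $V\subset R_{(2r+1)p}$ be the subspace of forms vanishing on $\Lambda$.

**3.5. Lemma.** — *Let $(E_1,\dots,E_r)\in V^r$ be general, and let $B\subset W$ be its zero scheme. Then:*

1. *$E_1,\dots,E_r$ have no common zero on $Z$, and $B$ is proper over $K$;*
2. *the covectors $d_WE_1,\dots,d_WE_r,d_W(H^p)$ are linearly independent at every point of $\pi(\Lambda)$; and*
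3. *$B$ is smooth of pure codimension $r$ in $W$.*

*Proof.* The space $V$ contains $\ell^p\cdot R_{2rp}$ for every linear form $\ell$ vanishing on $\Lambda$. So its base locus in $\mathbf P^n$ is supported on $\Lambda$, and by **1.10** it generates $1$-jets on $W\setminus\pi(\Lambda)$.

In particular, $V$ has no base points on $Z$. As $\dim Z\le r-1$ by **1.2**, a general $r$-tuple has no common zero there. Thus $\pi^{-1}(B)$ is closed in $\mathbf P^n$, and its image $B$ is proper. This is (1).

At $x\in\Lambda$, the differentials of elements of $V\otimes\bar K$ fill out the annihilator of $d\pi(\mathcal T_{\Lambda,x})$, by **1.10**. This space has dimension $n-m$ and contains the nonzero covector $d_W(H^p)$. So failure of (2) at $x$ means that $r$ vectors in a space of dimension $n-m-1$ are dependent. That is a condition of codimension $n-m-r>m=\dim\Lambda$, which proves (2).

Finally, $B$ is smooth of codimension $r$ along $\pi(\Lambda)$ by (2), and elsewhere by **1.11**. ∎

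### 3.6. The last equation

Fix $E_1,\dots,E_r$ and $B$ as in **3.5**. By **2.3**, the set
$$\Sigma:=B(K)\setminus\pi(U(K))$$
is finite. It is disjoint from $\pi(\Lambda)$, because $\pi|_\Lambda$ is a closed immersion by **1.8**. Note that $\Sigma$ does not depend on $f$.

By **3.4**(3) and **1.11**, a general tuple $f$ satisfies the following two conditions:

**(a)** the zero scheme of $F_f$ on $B\setminus\pi(Y)$ is smooth of codimension $1$; and

**(b)** $F_f$ vanishes at no point of $\Sigma$.

Since small tuples are Zariski dense, there is a small $f$ satisfying both. Fix one, and let
$$X:=\mathrm V(E_1,\dots,E_r,F_f)\subset W .$$

**3.7. Theorem.** — *The scheme $X$ is a geometrically simply connected Fano variety of dimension $n-r-1$ and Picard number $1$. The morphism $\pi$ restricts to a closed immersion $Y\hookrightarrow X$, under which $X(K)=Y(K)$.*

*Proof.* *Smoothness.* The scheme $X$ is closed in $B$, so it is proper. It is smooth of dimension $n-r-1$ away from $\pi(Y)$ by **3.6**(a), and along $\pi(Y)$ by **3.4**(1) and **3.5**(2).

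Let $\tilde X:=\pi^{-1}(X)$. By **3.5**(1), this is the zero scheme of $E_1,\dots,E_r,F_f$ in all of $\mathbf P^n$. It is homeomorphic to $X$, so it is a complete intersection of dimension $n-r-1\ge3$. In particular it is geometrically connected, and so $X$ is geometrically integral.

*The canonical bundle.* Adjunction on $W$, together with **1.4**(c), gives
$$\pi^*\omega_X\cong\mathcal O_{\tilde X}\big(-n-1+(p-1)r+r(2r+1)p+d\big)=\mathcal O_{\tilde X}(-\iota).$$
Since $\iota>0$ and $\tilde X\to X$ is finite and surjective, $\omega_X^{-1}$ is ample. Thus $X$ is Fano.

*Topology.* By Grothendieck's Lefschetz theorems [SGA2, XII.3.5 and XII.3.7], a complete intersection of dimension at least $3$ in projective space over $\bar K$, singular or not, is simply connected and has Picard group $\mathbf Z$. The map $\tilde X\to X$ is a universal homeomorphism, so $X_{\bar K}$ is simply connected. By **1.4**(a), the absolute Frobenius of $X_{\bar K}$ factors through $\tilde X_{\bar K}$. So the kernel of
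$$\pi^*\colon\operatorname{Pic}(X_{\bar K})\to\operatorname{Pic}(\tilde X_{\bar K})=\mathbf Z$$
is killed by $p$, and $X$ has Picard number $1$.

*Rational points.* The morphism $\pi|_Y$ is a closed immersion by **1.8**. It factors through $X$ because the $E_i$ and $F_f$ vanish on $Y$.

Let $\xi\in X(K)$. By **3.6**(b), $\xi\notin\Sigma$, so $\xi=\pi(x)$ for some $x\in U(K)$. Then $F_f(x)=0$, and so $x\in Y(K)$ by **3.4**(2). ∎

Together with the choice of $n$ in **3.2**, this proves Theorem A.

# 4. Applications

This Section deduces Theorems B and C by applying Theorem A to suitable schemes $Y$. Theorem C needs one more step, the passage from affine to projective equations, which is carried out in **4.3**.

**4.1. Corollary.** — *There is a Fano variety $X$ over $K$ of Picard number $1$ with $X(K)=\varnothing$ and $X(\mathbf A_K)^{\text{ét},\mathrm{Br}}\ne\varnothing$. In particular, $X(\mathbf A_K)^{\mathrm{Br}}\ne\varnothing$.*

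*Proof.* By [Poo10] when $p\ne2$, and by [Vir12] when $p=2$, there is a smooth, projective, geometrically integral threefold $Y$ over $K$ with
$$Y(K)=\varnothing\qquad\text{and}\qquad Y(\mathbf A_K)^{\text{ét},\mathrm{Br}}\ne\varnothing.$$
Let $Y\hookrightarrow X$ be given by Theorem A. Then $X(K)=\varnothing$. Finite étale torsors and Brauer classes pull back along morphisms, so $Y(\mathbf A_K)^{\text{ét},\mathrm{Br}}$ maps into $X(\mathbf A_K)^{\text{ét},\mathrm{Br}}$. ∎

**4.2. Corollary.** — *For each integer $\nu\ge1$, there is a Fano variety $X$ over $K$ of Picard number $1$ with exactly $\nu$ rational points. Every $K$-morphism $\mathbf P^1\to X$ is constant.*

*Proof.* Apply Theorem A to a set of $\nu$ rational points of $\mathbf P^1$. A nonconstant morphism from $\mathbf P^1$ has finite fibres, so it would produce infinitely many $K$-points. ∎

For the statements about algorithms, fix a presentation of $K$ as a finite extension of a rational function field over $\mathbf F_p$.

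**4.3. Lemma.** — *There is an algorithm which, given a finite system of polynomial equations over $K$, produces a projective $K$-scheme $Y$ such that $Y(K)\neq\varnothing$ if and only if the system has a solution in $K$.*

*Proof.* Fix disjoint sets $P_1$ and $P_2$, each consisting of two places of $K$. By the Albert–Brauer–Hasse–Noether Theorem, there is a quaternion division algebra $Q_i$ over $K$ ramified exactly at $P_i$. Moreover, a separable quadratic extension of $K$ embeds in $Q_i$ if no place of $P_i$ splits in it. See [Vig80, III.3].

On the projective space $\mathbf PQ_i\cong\mathbf P^3$, consider the rational function
$$\phi_i:=\mathrm{Trd}^2/\mathrm{Nrd}.$$
Its denominator vanishes at no $K$-point, since $Q_i$ is a division algebra.

Suppose $c\in K$ has valuation $1$ at both places of $P_i$. Then $z^2-cz+c$ is separable, and is Eisenstein at those places. So it has a root in $Q_i$. That root has reduced trace and reduced norm equal to $c$, and so $\phi_i$ takes the value $c$.

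By weak approximation, any $u\in K$ is a sum $c_1+c_2$ in which $c_i$ has valuation $1$ at both places of $P_i$. Therefore
$$\mathbf PQ_1(K)\times\mathbf PQ_2(K)\to K,\qquad(y,y')\mapsto\phi_1(y)+\phi_2(y')$$
is everywhere defined and surjective.

Given a system in unknowns $u_1,\dots,u_\nu$, substitute $u_j=\phi_1(y_j)+\phi_2(y_j')$, and clear denominators by multiplying by powers of the reduced norms. This gives a closed subscheme $Y\subset(\mathbf P^3\times\mathbf P^3)^\nu$ with the required property. The Segre embedding presents it in a projective space. ∎

**4.4. Theorem.** — *There is no algorithm which decides whether a Fano variety over $K$, given by equations in a projective space, has a $K$-point.*

*Proof.* By [Phe91, Vid94, Shl96, Eis03], no algorithm decides whether a finite system of polynomial equations over $K$ has a solution in $K$. By **4.3**, no algorithm decides whether a projective $K$-scheme has a $K$-point.

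Suppose there were an algorithm for Fano varieties. Given a projective scheme $Y$, run the following two searches in parallel.

The first lists the $K$-points of the ambient projective space, and stops upon finding one on $Y$.

The second lists all triples consisting of a closed subscheme $X$ of a projective space over $K$, a morphism $Y\to X$, and an integer $j\ge1$, such that $X$ is smooth, $\mathrm H^0(X,\mathcal O_X)=K$, and $\omega_X^{\otimes(-j)}\cong\mathcal O_X(1)$. These data are specified by finitely many polynomials, and the conditions can be checked by Gröbner basis computations. Each such $X$ is Fano. Apply the supposed algorithm to it, and stop if it reports that $X(K)=\varnothing$.

If $Y(K)\neq\varnothing$, the first search stops, and the second does not because $Y$ maps to each $X$. If $Y(K)=\varnothing$, the first search does not stop. The second does, since the Fano variety of Theorem A appears in the list under a pluri-anticanonical embedding. This decides whether $Y(K)$ is empty, a contradiction. ∎

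# Bibliography

[BV26] F. Bernasconi and D. Valloni, *Brauer–Manin obstruction from failure of Kodaira vanishing in positive characteristic*, arXiv:2605.28278 (2026).

[Cam92] F. Campana, *Connexité rationnelle des variétés de Fano*, Ann. Sci. École Norm. Sup. **25** (1992).

[CT03] J.-L. Colliot-Thélène, *Points rationnels sur les fibrations*, Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud. **12**, Springer, 2003.

[Eis03] K. Eisenträger, *Hilbert's tenth problem for algebraic function fields of characteristic 2*, Pacific J. Math. **210** (2003).

[Eke87] T. Ekedahl, *Foliations and inseparable morphisms*, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. **46**, Part 2, Amer. Math. Soc., 1987.

[Esn03] H. Esnault, *Varieties over a finite field with trivial Chow group of 0-cycles have a rational point*, Invent. Math. **151** (2003).

[Gra65] H. Grauert, *Mordells Vermutung über rationale Punkte auf algebraischen Kurven und Funktionenkörper*, Publ. Math. IHÉS **25** (1965).

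[KMM92] J. Kollár, Y. Miyaoka, and S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. **36** (1992).

[Kol95] J. Kollár, *Nonrational hypersurfaces*, J. Amer. Math. Soc. **8** (1995).

[KPS22] S. Kebekus, J. V. Pereira, and A. Smeets, *Failure of the Brauer–Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell*, Duke Math. J. **171** (2022).

[Lan52] S. Lang, *On quasi algebraic closure*, Ann. of Math. **55** (1952).

[MP97] Y. Miyaoka and T. Peternell, *Geometry of higher dimensional algebraic varieties*, DMV Seminar **26**, Birkhäuser, 1997.

[Phe91] T. Pheidas, *Hilbert's tenth problem for fields of rational functions over finite fields*, Invent. Math. **103** (1991).

[Poo01] B. Poonen, *The Hasse principle for complete intersections in projective space*, Rational points on algebraic varieties, Progr. Math. **199**, Birkhäuser, 2001.

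[Poo09a] B. Poonen, *Existence of rational points on smooth projective varieties*, J. Eur. Math. Soc. **11** (2009).

[Poo09b] B. Poonen, *Characterizing integers among rational numbers with a universal-existential formula*, Amer. J. Math. **131** (2009).

[Poo10] B. Poonen, *Insufficiency of the Brauer–Manin obstruction applied to étale covers*, Ann. of Math. **171** (2010).

[Sam66] P. Samuel, *Compléments à un article de Hans Grauert sur la conjecture de Mordell*, Publ. Math. IHÉS **29** (1966).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[Shl96] A. Shlapentokh, *Diophantine undecidability over algebraic function fields over finite fields of constants*, J. Number Theory **58** (1996).

[SW95] P. Sarnak and L. Wang, *Some hypersurfaces in $\mathbf P^4$ and the Hasse-principle*, C. R. Acad. Sci. Paris Sér. I Math. **321** (1995).

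[Tia17] Z. Tian, *Hasse principle for three classes of varieties over global function fields*, Duke Math. J. **166** (2017).

[Vid94] C. R. Videla, *Hilbert's tenth problem for rational function fields in characteristic 2*, Proc. Amer. Math. Soc. **120** (1994).

[Vig80] M.-F. Vignéras, *Arithmétique des algèbres de quaternions*, Lecture Notes in Math. **800**, Springer, 1980.

[Vir12] B. Viray, *Failure of the Hasse principle for Châtelet surfaces in characteristic 2*, J. Théor. Nombres Bordeaux **24** (2012).

[WW26] J. Waldron and J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924 (2026).
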